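\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,esint,hyperref}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diam}{diam}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\begin{document}

\title{Invariance principles in degenerate environments\\for random walks with divergence free drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the quenched invariance principle and the law of the iterated logarithm for non-reversible random walks in ergodic, doubly stochastic environments on $\Z^d$. The assumptions are that the jumps have a finite second moment, that the nearest neighbor resistances are integrable, and that the centered local drift belongs to $H_{-1}$. This solves T\'oth's problem of removing uniform ellipticity from the quenched theory of these walks.

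No stream tensor is required, the rates may depend on time, and the mean velocity may be nonzero. For static environments with zero velocity, the condition on the resistances can be replaced by a percolation assumption. The proofs use the generator together with its adjoint, and do not involve heat kernel bounds.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the continuous time random walk $X$ on $\Z^d$ with generator
\[
Lf(x)=\sum_{z\neq0}p_z(t,x)\big(f(x+z)-f(x)\big),
\]
together with the adjoint operator
\[
L^*f(x)=\sum_{z\neq0}p^*_z(t,x)\big(f(x+z)-f(x)\big),\qquad p_z^*(t,x)=p_{-z}(t,x+z).
\]
The rates are random: $p_z(t,x)=p_z(\tau_{t,x}\omega)\geq0$, where $\tau$ is an ergodic action of $\R\times\Z^d$ on a probability space $(\Omega,\Pp)$. The environment is \emph{static} if $\tau_{t,0}$ is the identity. Throughout, it is \emph{doubly stochastic}:
\begin{equation}\label{eq:DS}
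\sum_zp_z=\sum_zp_z^*.
\end{equation}
With $s_z=\frac12(p_z+p_z^*)$ and $b_z=\frac12(p_z-p_z^*)$, this says that $L$ is the sum of a symmetric operator with conductances $s$ and a divergence free drift $b$. The local drift and the mean velocity are
\[
V=\sum_zzp_z,\qquad v=\E V.
\]

Let $P^\omega$ be the law of the walk started at $X_0=0$ in the environment $\omega$. We study two properties, for a deterministic, positive definite matrix $\Sigma$. The \emph{quenched invariance principle} holds at $\omega$ if, under $P^\omega$,
\[
\left(\frac{X_{nt}-ntv}{\sqrt n}\right)_{t\geq0}\Longrightarrow\text{Brownian motion with covariance }\Sigma
\]
in the Skorokhod topology. The \emph{law of the iterated logarithm} holds at $\omega$ if, $P^\omega$-almost surely,
\[
\limsup_{t\to\infty}\frac{\xi\cdot(X_t-tv)}{\sqrt{2t\log\log t}}=\sqrt{\xi\cdot\Sigma\xi}\qquad\text{for all }\xi\in\R^d.
\]
Our assumptions are the following.
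\begin{enumerate}
\item[(A1)] $\E\sum_zp_z|z|^2<\infty$.
\item[(A2)] $\E[1/s_{e_i}]<\infty$ for $i=1,\dots,d$.
\item[(A3)] The $H_{-1}$ condition: there is $C>0$ such that, for all bounded $u:\Omega\to\R$,
\[
\big|\E[(V-v)u]\big|^2\leq C\,\E\sum_zs_z(u\circ\tau_{0,z}-u)^2.
\]
\end{enumerate}

The method has a parallel in the work of Sakellaris \cite{Sak} on boundary value problems with drifts. There, an integration by parts taken from \cite{KP} converts a term in divergence form into a divergence free drift, both for an operator and for its adjoint, and estimates for one of the two operators are used to solve problems for the other. Here a similar conversion goes in the opposite direction: under (A3), the centered drifts of $L$ and $L^*$ are both divergences. This leads to two a priori estimates, each of which involves $L$ and $L^*$ at once, and neither of which uses ellipticity.

The main results are stated next; they are proved as theorems \ref{Main} and \ref{Percolation}.

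\begin{thm}\label{IntroMain}
Let $d\geq1$, and suppose that a doubly stochastic environment satisfies (A1), (A2) and (A3). Then the quenched invariance principle and the law of the iterated logarithm hold at almost every $\omega$.
\end{thm}

\begin{thm}\label{IntroPercolation}
Let $d\geq2$, and suppose that a static doubly stochastic environment satisfies (A1) and (A3), with $v=0$. Suppose that $s$ is bounded below by a positive constant on the open edges of a supercritical Bernoulli bond percolation, which is a stationary function of $\omega$. Then the same conclusions hold at almost every $\omega$ for which the origin is joined to the infinite open cluster by edges with $s>0$.
\end{thm}

The two classes of drifts that are usually considered satisfy (A3) as soon as a first moment is finite. The definitions are given in section \ref{sec:Classes}.

\begin{cor}\label{IntroCor}
Assume (A2). The conclusions of theorem \ref{IntroMain} hold in each of the following cases.
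\begin{enumerate}[i)]
\item The walk has nearest neighbor jumps with integrable rates, and $b$ is a constant plus the curl of a stream tensor $h$ with $\E[h_{k,l}^2/s_l]<\infty$.
\item The rates are a superposition of oriented cycles $c$ with weights $w_c$, and $\E\sum_{c\ni0}w_c(\diam c)^2<\infty$.
\end{enumerate}
\end{cor}

For diffusions with divergence free drifts we refer to \cite{Oel} and \cite{FK}. On the lattice, Kozma and T\'oth \cite{KT} considered static, bounded, nearest neighbor rates, with $s$ bounded below and $v=0$, and showed that (A3) implies the central limit theorem in probability with respect to $\omega$. In the same setting T\'oth \cite{Toth18} obtained quenched convergence of the finite dimensional distributions when the stream tensor is in $L^{2+\e}$, and he stated the relaxation of ellipticity as an open problem. His recent paper \cite{Toth26} relaxes ellipticity for the theorem in probability. Quenched invariance principles for rates with a cycle decomposition are due to Deuschel and K\"osters \cite{DK}, for bounded cycles and elliptic rates, and to Deuschel, Slowik and Weng \cite{DSW}, for degenerate rates. The last paper is the closest to ours. Its moment conditions depend on the dimension, and are modeled on the condition $s\in L^p$, $1/s\in L^q$, $1/p+1/q<2/d$ of \cite{ADS}. For symmetric rates, where (A3) is automatic, see also \cite{BS}, \cite{ACDS} and \cite{BCKW}.

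We note that (A1) and (A2) cannot be replaced by moments of order less than one, by the example in \cite{BBT}, and that without (A3) the walk can be superdiffusive even if $s$ is constant \cite{LTV}. We make no claim for environments that satisfy neither (A2) nor the percolation assumption.

Under (A1) and (A2) the corrector need not be sublinear at every site \cite{BCKW}, so the iteration methods of \cite{ADS} and \cite{DSW} are not available. We control the corrector only at the sites that the walk visits. This goal was proposed for reversible walks in \cite{BCKW}, and was reached for periodic reversible diffusions in \cite{BM}.

\subsection{Summary}
In section 2 we write the drifts in divergence form, verify (A3) for the classes in corollary \ref{IntroCor}, and identify the time reversal of the walk.

Section 3 contains the a priori estimates. The first bounds the change of a solution along the walk, during a stay of the environment in a given set, by the energy of the solution on that set. It rests on the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}, whose non-reversible form appears in \cite{Wu} and \cite{SVY}. The second bounds the time derivative of spatial averages of a solution, in a frame that moves with velocity $v$.

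In section 4 we construct the corrector. In section 5 we show that it is sublinear outside a set of density zero, and then that it is sublinear along the walk. The latter is the main step: in order to make the corrector of size $2^k$, the walk has to cross a certain set $A_k$ of environments, and these sets have bounded overlap.

Theorem \ref{IntroMain} is deduced in section 6, by the method of harmonic coordinates \cite{Koz}. Section 7 treats percolation clusters.

\section{Preliminaries}
This section fixes the notation and collects the basic properties of the walk. We always assume \eqref{eq:DS} and (A1); the other assumptions are mentioned when they are needed.

\subsection{Definitions}
The probability space $(\Omega,\Pp)$ is standard, and the action $\tau$ is jointly measurable, measure preserving and ergodic. We write $\tau_z=\tau_{0,z}$, and $f(t,x)=f(\tau_{t,x}\omega)$ for a function $f$ on $\Omega$. The norm $|\cdot|$ on $\R^d$ is the maximum norm. Let $\mu$ be the common value of the sums in \eqref{eq:DS}. Then
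\[
\E\mu<\infty,\qquad\sum_zs_z=\mu,\qquad s_{-z}\circ\tau_z=s_z,\qquad p_z,\,p_z^*\leq2s_z.
\]

A \emph{field} is a family $\eta=(\eta_z)_{z\neq0}$ of functions on $\Omega$ with $\eta_{-z}\circ\tau_z=-\eta_z$. Let $\Hh$ be the Hilbert space of fields with finite norm for the product
\[
\langle\eta,\eta'\rangle=\frac12\E\sum_zs_z\eta_z\eta_z'.
\]
By stationarity,
\begin{equation}\label{eq:SameEnergy}
\E\sum_zp_z\eta_z^2=\E\sum_zp_z^*\eta_z^2=2\|\eta\|^2.
\end{equation}
In particular, the coordinate fields $\iota^j_z=z_j$ belong to $\Hh$. We define
\[
\nabla_zu=u\circ\tau_z-u,\qquad\dive\eta=\sum_zs_z\eta_z.
\]
If $\eta\in\Hh$, then $\dive\eta$ and $\sum_zp_z\eta_z$ are integrable. If also $\E[\mu u^2]<\infty$, then $\|\nabla u\|^2\leq2\E[\mu u^2]$, and
\begin{equation}\label{eq:Parts}
\E[u\dive\eta]=-\langle\nabla u,\eta\rangle.
\end{equation}
Similarly, for almost all $\omega$ and $t$, and all finitely supported $g:\Z^d\to\R$,
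\begin{equation}\label{eq:LatticeParts}
\sum_xg(x)\dive\eta(t,x)=-\frac12\sum_{x,z}s_z(t,x)\eta_z(t,x)\big(g(x+z)-g(x)\big).
\end{equation}
We denote by $\Hh_\nabla$ the closure in $\Hh$ of the gradients of bounded functions.

\begin{dfn}
A \emph{cocycle} is a measurable function $\chi(\omega,g)$, $g\in\R\times\Z^d$, for which there is $\beta\in L^1(\Pp)$ such that
\[
\chi(\tau_g\omega,h)=\chi(\omega,g+h)-\chi(\omega,g),\qquad\chi(\omega,(t,0))=\int_0^t\beta(r,0)\,dr
\]
for all $g,h,t$, and all $\omega$ in an invariant set of full measure. Its \emph{gradient} is the field $\gamma_z=\chi(\omega,(0,z))$. Given $\theta\in\Hh$, we say that $\chi$ \emph{solves} $(\partial_t+L)\chi=-\dive\theta$ if $\gamma\in\Hh$ and
\begin{equation}\label{eq:Corrector}
\beta+\sum_zp_z\gamma_z=-\dive\theta.
\end{equation}
\end{dfn}
We write $\chi(t,x)$ when $\omega$ is fixed. This function is locally absolutely continuous in $t$, with derivative $\beta(t,x)$, and $\chi(0,0)=0$.

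For $R\geq1$ and $\delta\in(0,1]$ we use the moving boxes
\[
B(t,R)=\{x\in\Z^d:|x-tv|\leq R\},\qquad Q_\delta(R)=\{(t,x):|t|\leq\delta R^2,\ x\in B(t,R)\},
\]
and we set $Q(R)=Q_1(R)$. Note that $R^d\leq\#B(t,R)\leq(3R)^d$, and that $Q(R)+Q(R')\subseteq Q(R+R')$. The measure of a set $E\subseteq\R\times\Z^d$, for the product of Lebesgue and counting measure, is denoted by $|E|$.

\begin{dfn}
A cocycle $\chi$ is \emph{sublinear in density} if, almost surely, for every $\e>0$,
\begin{equation}\label{eq:Density}
\big|\{g\in Q(R):|\chi(\omega,g)|>\e R\}\big|=o(R^{d+2})\qquad\text{as }R\to\infty.
\end{equation}
\end{dfn}

\subsection{Drifts in divergence form}\label{sec:Classes}
Condition (A3) will be used through the next lemma. Let $V^*=\sum_zzp_z^*$ be the local drift of $L^*$.

\begin{lemma}\label{DivergenceForm}
Condition (A3) holds if and only if there exist $\Theta^1,\dots,\Theta^d\in\Hh$ with $V_j-v_j=\dive\Theta^j$. In this case,
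\[
V_j^*+v_j=\dive(2\iota^j-\Theta^j).
\]
\end{lemma}
\begin{proof}
Condition (A3) states that $\nabla u\mapsto\E[(V_j-v_j)u]$ defines a bounded functional on $\Hh_\nabla$. The equivalence thus follows from the Riesz representation theorem and \eqref{eq:Parts}. The last identity holds because $V_j+V_j^*=2\dive\iota^j$.
\end{proof}

Suppose that the walk has nearest neighbor jumps. As in \cite{KT}, a \emph{stream tensor} is a family of functions $h_{k,l}$ on $\Omega$, indexed by $k,l\in\{\pm e_1,\dots,\pm e_d\}$, with
\[
h_{k,l}=-h_{-k,l}\circ\tau_k=-h_{k,-l}\circ\tau_l=-h_{l,k}.
\]

\begin{lemma}\label{Stream}
Suppose that $s_l>0$, that $b_k=\bar b_k+\sum_lh_{k,l}$ for constants $\bar b_k$, and that $\E[h_{k,l}^2/s_l]<\infty$ for all $k,l$. Then (A3) holds.
\end{lemma}
\begin{proof}
For each $k$, the formula $\eta^k_l=h_{k,l}/s_l$ defines a field in $\Hh$, and
\[
V_j=\sum_kk_j\bar b_k+\dive\Big(\iota^j+\sum_kk_j\eta^k\Big).
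\]
Divergences have mean zero, so the first sum equals $v_j$, and lemma \ref{DivergenceForm} applies.
\end{proof}

A \emph{cycle} $c$ is a cyclically ordered list $x_0,x_1,\dots,x_n=x_0$ of $n=\#c\geq2$ distinct sites. Consider weights $w_c:\Omega\to[0,\infty)$ with $w_{c+x}=w_c\circ\tau_x$, and let $p_z$ be the sum of the $w_c$ over the cycles in which $z$ follows $0$. Both sides of \eqref{eq:DS} are then equal to $\sum_{c\ni0}w_c$.

\begin{lemma}\label{Cycles}
If $m=\E\sum_{c\ni0}w_c(\diam c)^2<\infty$, then (A1) and (A3) hold, with $v=0$.
\end{lemma}
\begin{proof}
Condition (A1) is immediate. By stationarity, in an expected sum over the cycles through $0$ we may replace the origin by an average over the sites of the cycle. Hence, for bounded $u$, and with $u_i=u\circ\tau_{x_i}$,
\[
\E[Vu]=\E\sum_{c\ni0}\frac{w_c}{\#c}\sum_i(x_{i+1}-x_i)u_i=-\E\sum_{c\ni0}\frac{w_c}{\#c}\sum_ix_{i+1}(u_{i+1}-u_i).
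\]
We use that $|x_{i+1}|\leq\diam c$, undo the averaging, and apply the Cauchy-Schwarz inequality. This gives $|\E[Vu]|^2\leq m\,\E\sum_zp_z(\nabla_zu)^2=2m\|\nabla u\|^2$. The choice $u=1$ shows that $v=0$.
\end{proof}

\subsection{The walk and its adjoint}
On an invariant set of full measure, the functions $\mu(\cdot,x)$ are locally integrable, so the walk is defined up to a possible explosion time. We take its paths to be right continuous, and we write
\[
\omega_t=\tau_{t,X_t}\omega,\qquad\omega_{t-}=\tau_{t,X_{t-}}\omega,\qquad\Delta X_t=X_t-X_{t-}.
\]
Let $\mathbf P$ be the joint law of $(\omega,X)$, with expectation $\mathbf E$. The \emph{adjoint walk} starts at $0$ and has rates $p^*_z(-t,x)$ at time $t$. It is the walk associated with $p^*$ and the action $(t,x)\mapsto\tau_{-t,x}$, and we denote the corresponding joint law by $\widehat{\mathbf P}$.

\begin{lemma}\label{Reversal}
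Almost surely, neither walk explodes. For each $T>0$, the law under $\mathbf P$ of
\[
\Big(\omega_T,\ (X_{(T-t)-}-X_T)_{0\leq t\leq T}\Big)
\]
is $\widehat{\mathbf P}$, restricted to the time interval $[0,T]$. In particular, $\omega_T$ has law $\Pp$.
\end{lemma}
\begin{proof}
A path on $[0,T]$ that visits $0=x_0,x_1,\dots,x_n$, with jumps at $t_1<\dots<t_n$, has density
\[
\exp\Big(-\int_0^T\mu(t,X_t)\,dt\Big)\prod_{i=1}^np_{x_i-x_{i-1}}(t_i,x_{i-1})
\]
with respect to $dt_1\cdots dt_n$. By \eqref{eq:DS} and the definition of $p^*$, this is also the density of the reversed path for the adjoint walk in the environment $\tau_{T,x_n}\omega$. Since $\tau_{T,x_n}$ preserves $\Pp$, the two laws correspond on the events that there is no explosion by time $T$.

It follows that the law of $\omega_t$, restricted to the event of no explosion by time $t$, is dominated by $\Pp$. The expected number of jumps in $[0,T]$ is therefore at most $T\,\E\mu$, which excludes explosion. The same argument applies to the adjoint walk.
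\end{proof}

By lemma \ref{Reversal} and the Markov property, the maps $S_t(\omega,X)=(\omega_t,X_{t+\cdot}-X_t)$ preserve $\mathbf P$.

\begin{lemma}\label{Ergodicity}
Every bounded function which is invariant under all the $S_t$ is almost surely of the form $f(\omega)$, where $f$ is invariant under time shifts and $\|\nabla f\|=0$. If (A2) holds, then $(S_t)$ is ergodic.
\end{lemma}
\begin{proof}
Let $F$ be such a function, and let $f(\omega)$ be its expectation under $P^\omega$. By the Markov property, $f(\omega_t)$ is a martingale that converges to $F$ in $L^2(\mathbf P)$. Its norm is constant, so $F=f(\omega_t)=f(\omega)$ almost surely, for each $t$.

With positive $P^\omega$-probability there is no jump before time $t$; hence $f\circ\tau_{t,0}=f$ almost surely. If $\int_0^1p_z(r,0)\,dr>0$, then $P^\omega(X_1=z)>0$, so $\nabla_zf=0$ almost surely on this event. Since $\nabla_zf$ is invariant under time shifts,
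\[
\E\big[p_z(\nabla_zf)^2\big]=\E\Big[(\nabla_zf)^2\int_0^1p_z(r,0)\,dr\Big]=0,
\]
and $\|\nabla f\|=0$ by \eqref{eq:SameEnergy}. Under (A2) we have $s_{e_i}>0$, so $f$ is invariant under the whole action, and is constant.
\end{proof}

For any family of functions $f=(f_z)$ with $\E\sum_zp_zf_z^2<\infty$, the compensated sum
\[
M_t[f]=\sum_{0<r\leq t,\ \Delta X_r\neq0}f_{\Delta X_r}(\omega_{r-})-\int_0^t\sum_z(p_zf_z)(\omega_r)\,dr
\]
is a square integrable martingale under $\mathbf P$, and under almost every $P^\omega$. Its predictable bracket is $\int_0^t\sum_z(p_zf_z^2)(\omega_r)\,dr$, so Doob's inequality gives
\begin{equation}\label{eq:Doob}
\mathbf E\sup_{t\leq T}M_t[f]^2\leq4T\,\E\sum_zp_zf_z^2.
\end{equation}
The same holds for the adjoint walk, with $p^*$ in place of $p$.

\subsection{Limit theorems}\label{sec:Limit}
Besides Birkhoff's theorem, we will use the following classical results.
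\begin{enumerate}[i)]
\item Let $f\in L^1(\Pp)$ and $\delta\in(0,1]$. Almost surely, as $R\to\infty$, the average of $f(t,x)$ over $Q_\delta(R)$ converges to $\E f$, and the average of $f(0,x)$ over $B(0,R)$ converges to a function with mean $\E f$. These are cases of Tempelman's ergodic theorem \cite[Chapter 6]{Kre}, which applies because the sets are increasing, asymptotically invariant, and satisfy $Q_\delta(R)-Q_\delta(R)\subseteq Q_\delta(2R)$.
\item Let $M$ be a square integrable martingale in $\R^d$ with $M_0=0$, and let $\nu$ be the compensator of its jump measure. Suppose that, in probability as $t\to\infty$, and for every $\e>0$,
\[
\frac{\langle M^i,M^j\rangle_t}{t}\to\Sigma_{ij},\qquad\frac1t\int_{[0,t]\times\{|y|>\e\sqrt t\}}|y|^2\,d\nu\to0.
\]
Then $(M_{nt}/\sqrt n)_{t\geq0}$ converges to Brownian motion with covariance $\Sigma$ \cite[Theorem VIII.3.22]{JS}.
\item The partial sums $M_n$ of a stationary, ergodic sequence of real martingale differences with variance $\sigma^2<\infty$ satisfy $\limsup M_n/\sqrt{2n\log\log n}=\sigma$ almost surely \cite{Sto}.
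\end{enumerate}

\section{A priori estimates}
In this section $\theta\in\Hh$, and $\chi$ is a cocycle that solves $(\partial_t+L)\chi=-\dive\theta$. We do not assume (A2). We set
\begin{equation}\label{eq:W}
W=\sum_zs_z(\gamma_z^2+\theta_z^2)\in L^1(\Pp),\qquad Y_t=\chi(t,X_t).
\end{equation}

\subsection{The crossing estimate}
Given $A\subseteq\Omega$, we say that the walk \emph{stays in $A$ during} $(t_1,t_2]$ if $\omega_r\in A$ and $\omega_{r-}\in A$ for all $r\in(t_1,t_2]$.

\begin{prop}[Crossing estimate]\label{Crossing}
Let $A\subseteq\Omega$ be measurable, and let $T>0$. There is a random variable $Z=Z(A,T)$ with
\[
\mathbf EZ^2\leq CT\,\E[\one_AW],
\]
such that, almost surely, $|Y_{t_2}-Y_{t_1}|\leq Z$ for every interval $(t_1,t_2]\subseteq[0,T]$ during which the walk stays in $A$. The constant $C$ is universal.
\end{prop}
\begin{proof}
All sums over $r$ below are over jump times. The definition of a cocycle shows that
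\begin{equation}\label{eq:Y}
Y_t=\sum_{0<r\leq t}\gamma_{\Delta X_r}(\omega_{r-})+\int_0^t\beta(\omega_r)\,dr.
\end{equation}
Let $M=M[f]$, with $f_z=\one_A(\gamma_z+\theta_z/2)$, and let
\[
N_t=-\frac12\sum_{0<r\leq t}\one_A(\omega_r)\,\theta_{\Delta X_r}(\omega_{r-})-\frac12\int_0^t\one_A(\omega_r)\sum_z(p_z^*\theta_z)(\omega_r)\,dr.
\]
Suppose that the walk stays in $A$ during $(t_1,t_2]$. On this interval all the indicators are equal to $1$. Hence the jumps of $M+N$ are $\gamma_{\Delta X_r}(\omega_{r-})$, and between jumps its derivative is
\[
-\sum_zp_z\gamma_z-\frac12\sum_z(p_z+p_z^*)\theta_z=-\sum_zp_z\gamma_z-\dive\theta=\beta,
\]
evaluated at $\omega_r$. By \eqref{eq:Y},
\[
Y_{t_2}-Y_{t_1}=(M_{t_2}-M_{t_1})+(N_{t_2}-N_{t_1}).
\]

We now reverse time on $[0,T]$. By lemma \ref{Reversal}, the reversed path is the adjoint walk; let $\widehat M$ be its compensated sum for the functions $\hat f_z=\one_A\theta_z/2$. A jump of $X$ at time $r$ becomes a jump by $-\Delta X_r$, at time $T-r$, from the environment $\omega_r$. Since $\theta$ is a field,
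\[
\hat f_{-\Delta X_r}(\omega_r)=-\frac12\one_A(\omega_r)\,\theta_{\Delta X_r}(\omega_{r-}).
\]
Almost surely there is no jump at $T$, and then $N_T-N_t=\widehat M_{(T-t)-}$ for all $t<T$. We can thus take
\[
Z=2\sup_{t\leq T}|M_t|+2\sup_{t\leq T}|\widehat M_t|.
\]
The bound on $\mathbf EZ^2$ follows from \eqref{eq:Doob} for the two walks, since $p_z,p_z^*\leq2s_z$.
\end{proof}

Note that $t_1$ and $t_2$ need not be stopping times for either walk.

\subsection{An estimate on moving averages}
Fix a nonnegative $\phi\in C_c^\infty((-1,1)^d)$ with integral $1$, let $\psi=\arctan$, and define
\begin{equation}\label{eq:m}
m_R(t)=\frac1{R^d}\sum_x\phi\Big(\frac{x-tv}R\Big)\psi\Big(\frac{\chi(t,x)}R\Big).
\end{equation}
We compose with the bounded function $\psi$ because no weighted Poincar\'e inequality is available to control $\chi$ itself.

\begin{prop}\label{Moving}
Assume (A3). There is $U\in L^1(\Pp)$ such that, almost surely, for every $R\geq1$ and almost every $t$,
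\[
|m_R'(t)|\leq\frac1{R^{d+2}}\sum_{x\in B(t,R)}U(t,x).
\]
\end{prop}
\begin{proof}
With $\Theta^j$ as in lemma \ref{DivergenceForm}, set
\[
a_z=s_z\Big(|z|^2+\gamma_z^2+\theta_z^2+\sum_j(\Theta_z^j)^2\Big),\qquad U_0=\sum_za_z\in L^1(\Pp).
\]
For almost all $\omega$ and $t$, at every point $(t,x)$ the function $U_0$ is finite, $\partial_t\chi=\beta$, and the identities in \eqref{eq:DS}, \eqref{eq:Corrector} and lemma \ref{DivergenceForm} hold. We fix such a $t$, omit it from the notation, and put $B=B(t,R)$. We write $I\approx J$ if
\[
|I-J|\leq CR^{-2}\sum_{x\in B}U_0(x),
\]
where $C$ depends on $d$ and $\phi$. Since $a_z(x)=a_{-z}(x+z)$, a sum over the pairs $(x,z)$ with $x\in B$ or $x+z\in B$ is $\approx0$ whenever its terms are bounded by $CR^{-2}a_z(x)$.

Let $\zeta(x)=\phi((x-tv)/R)$, $f=\psi(\chi/R)$ and $g=R^{-1}\zeta\psi'(\chi/R)$. By \eqref{eq:Corrector},
\[
R^dm_R'=-\sum_j\sum_xv_jf\,\partial_j\zeta-\sum_xg\sum_zp_z\gamma_z-\sum_xg\dive\theta.
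\]
Taylor's formula gives $|f(x+z)-f(x)-R^{-1}\psi'(\chi(x)/R)\gamma_z(x)|\leq CR^{-2}\gamma_z(x)^2$. Also, the quantity $\zeta(x+z)-\zeta(x)-\sum_jz_j\partial_j\zeta(x)$ is bounded by $CR^{-2}|z|^2$, and vanishes unless $x$ or $x+z$ is in $B$. Since $f$ is bounded, we obtain
\[
\sum_xg\sum_zp_z\gamma_z\approx\sum_x\zeta\,Lf=\sum_xf\,L^*\zeta\approx\sum_j\sum_xV_j^*f\,\partial_j\zeta,
\]
where the equality uses \eqref{eq:DS}. Lemma \ref{DivergenceForm} now shows that
\[
R^dm_R'\approx-\sum_j\sum_xf\,\partial_j\zeta\,\dive(2\iota^j-\Theta^j)-\sum_xg\dive\theta.
\]
The functions $f\partial_j\zeta$ and $g$ vanish outside $B$, and their increments from $x$ to $x+z$ are bounded by $CR^{-2}(|z|+|\gamma_z(x)|)$. By \eqref{eq:LatticeParts}, the right hand side is $\approx0$. Hence we can take $U=CU_0$.
\end{proof}

\section{Solvability of the corrector equation}
The bilinear form of $\partial_t+L$ is not coercive, so we add a zero order term, as in \cite[Section 4]{Sak}, and a second order term in time. Similar constructions appear in \cite{ACDS} and \cite{DSW}.

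Let $D$ be the generator of the group $u\mapsto u\circ\tau_{t,0}$ on $L^2(\Pp)$. It is skew-adjoint and commutes with the $\tau_z$. We call $w$ a \emph{test function} if it belongs to the domain of $D$, and both $w$ and $Dw$ are bounded.

\begin{lemma}\label{Weak}
Let $\theta\in\Hh$. There exist $\gamma\in\Hh_\nabla$ and $u_n\in L^2((1+\mu)\Pp)$ such that $\nabla u_n\to\gamma$ weakly in $\Hh_\nabla$ and, with $\beta$ defined by \eqref{eq:Corrector},
\[
\E[u_nDw]\to-\E[\beta w]\qquad\text{for every test function }w.
\]
If the environment is static, then $\beta=0$.
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the Hilbert space of functions in the domain of $D$ with finite norm for the product $(u,w)_{\mathcal K}=\E[(1+\mu)uw+Du\,Dw]$. It contains the test functions, and truncation shows that $\nabla u\in\Hh_\nabla$ for $u\in\mathcal K$. The form
\[
\alpha_n(u,w)=\frac1n(u,w)_{\mathcal K}+\E[u\,Dw]-\E\Big[w\sum_zp_z\nabla_zu\Big]
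\]
is bounded on $\mathcal K$. We have $\E[u\,Du]=0$ and $-2u\nabla_zu=(\nabla_zu)^2-\nabla_z(u^2)$, while $\E\sum_zp_z\nabla_z(u^2)=0$ by \eqref{eq:DS}. Therefore
\[
\alpha_n(u,u)=\frac1n\|u\|_{\mathcal K}^2+\|\nabla u\|^2.
\]
The Lax-Milgram theorem provides $u_n\in\mathcal K$ with $\alpha_n(u_n,w)=\E[w\dive\theta]$ for all $w\in\mathcal K$. Taking $w=u_n$ and using \eqref{eq:Parts}, we find that $\|\nabla u_n\|\leq\|\theta\|$ and $\|u_n\|_{\mathcal K}\leq\sqrt n\|\theta\|$.

Along a subsequence, $\nabla u_n$ converges weakly to some $\gamma\in\Hh_\nabla$. For a test function $w$, the first term of $\alpha_n(u_n,w)$ tends to $0$, and the last tends to $-\E[w\sum_zp_z\gamma_z]$. This gives the stated limit. In the static case $D=0$, so $\E[\beta w]=0$ for every bounded $w$.
\end{proof}

Assume now (A2). By the Cauchy-Schwarz inequality, $\E|\eta_{e_i}|\leq C\|\eta\|$ for $\eta\in\Hh$. Summing along a lattice path, we obtain $\E|\nabla_zu|\leq C|z|\,\|\nabla u\|$. Hence each $\gamma\in\Hh_\nabla$ has a version for which $\gamma\mapsto\gamma_z$ is bounded from $\Hh_\nabla$ to $L^1(\Pp)$ for every $z$. With $\gamma_0=0$, this version satisfies
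\begin{equation}\label{eq:Closed}
\gamma_{z+y}=\gamma_z+\gamma_y\circ\tau_z,\qquad\E\gamma_z=0,
\end{equation}
as well as
\begin{equation}\label{eq:L1Closure}
\inf_{u\text{ bounded}}\ \E\sum_{i=1}^d|\gamma_{e_i}-\nabla_{e_i}u|=0.
\end{equation}

\begin{prop}\label{Existence}
Assume (A2). For every $\theta\in\Hh$ there is a cocycle $\chi$ that solves $(\partial_t+L)\chi=-\dive\theta$, and whose gradient satisfies \eqref{eq:Closed} and \eqref{eq:L1Closure}.
\end{prop}
\begin{proof}
Take $\gamma$ and $\beta$ from lemma \ref{Weak}. If $w$ is a test function, so is $\nabla_{-z}w$, and therefore
\[
\E[\gamma_zDw]=\lim_n\E[\nabla_zu_n\,Dw]=\lim_n\E[u_nD\nabla_{-z}w]=-\E[w\nabla_z\beta].
\]
For bounded $f$, the function $w=\int_0^tf\circ\tau_{-r,0}\,dr$ is a test function, with $Dw=f-f\circ\tau_{-t,0}$. Since $f$ is arbitrary, we conclude that for each $t$, almost surely,
\begin{equation}\label{eq:Compatible}
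\gamma_z(t,0)=\gamma_z(0,0)+\int_0^t\big(\beta(r,z)-\beta(r,0)\big)\,dr.
\end{equation}

Consider the set of $\omega$ such that, for all $x,y,z$, the function $\beta(\cdot,x)$ is locally integrable, $\gamma_z(\cdot,x)$ agrees almost everywhere with a primitive of $\nabla_z\beta(\cdot,x)$, and the first identity in \eqref{eq:Closed} holds at $\tau_{t,x}\omega$ for almost all $t$. This set is invariant, and it has full measure by Fubini's theorem. On it we replace $\gamma_z$ by $\lim_{h\downarrow0}h^{-1}\int_0^h\gamma_z(r,0)\,dr$, which changes $\gamma_z$ only on a null set. Then \eqref{eq:Compatible} and the first identity in \eqref{eq:Closed} hold at every point of this set, for all $t$. Together they show that
\[
\chi(t,x)=\gamma_x(\omega)+\int_0^t\beta(r,x)\,dr
\]
is a cocycle with gradient $\gamma$.
\end{proof}

\section{Sublinearity}
We next estimate the growth of the cocycles constructed above, first at most points of a large box, and then at the points visited by the walk.

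\subsection{Sublinearity in density}
Let $c_R(t)$ be the average of $\chi(t,\cdot)$ over $B(t,R)$, and set
\[
O_R(t)=\frac1{R\,\#B(t,R)}\sum_{x\in B(t,R)}|\chi(t,x)-c_R(t)|.
\]
The estimate in the space variable is standard, and does not use the equation.

\begin{lemma}\label{Flat}
Let $\chi$ be a cocycle whose gradient satisfies \eqref{eq:L1Closure}, and let $\delta\in(0,1]$. Then, almost surely, as $R\to\infty$,
\[
\fint_{-\delta R^2}^{\delta R^2}O_R(t)\,dt\to0,\qquad\frac1{R^{d+1}}\sum_{x\in B(0,R)}|\chi(0,x)|\to0.
\]
\end{lemma}
\begin{proof}
For bounded $u$, let $f_u=\sum_i|\gamma_{e_i}-\nabla_{e_i}u|$. The $\ell^1$ Poincar\'e inequality in $B(t,R)$, applied to $\chi(t,\cdot)-u(t,\cdot)$, gives
\[
O_R(t)\leq\frac{2\sup|u|}R+\frac{C}{R^d}\sum_{x\in B(t,R)}f_u(t,x).
\]
By the ergodic theorem, the upper limits of $O_R(0)$ and of the time average of $O_R$ have expectation at most $C\,\E f_u$. By \eqref{eq:L1Closure}, both vanish almost surely. Finally, $|c_R(0)-c_{R/2}(0)|\leq CR\,O_R(0)=o(R)$, and summing over dyadic scales shows that $c_R(0)=o(R)$. Together with $O_R(0)\to0$, this gives the second limit.
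\end{proof}

For the time variable we apply proposition \ref{Moving}, in a box that is much wider than the diffusive scale.

\begin{prop}\label{InDensity}
Assume (A2) and (A3). Then the cocycle of proposition \ref{Existence} is sublinear in density.
\end{prop}
\begin{proof}
Fix a rational $\delta\in(0,1)$, and recall $m_R$ from \eqref{eq:m}. By lemma \ref{Flat}, $m_R(0)\to0$. Since $m_R$ is locally absolutely continuous, proposition \ref{Moving} and the ergodic theorem show that, almost surely,
\[
\limsup_{R\to\infty}\sup_{|t|\leq\delta R^2}|m_R(t)|\leq C_0\delta,\qquad C_0=2\cdot3^d\,\E U.
\]
The weights $R^{-d}\phi((x-tv)/R)$ have sum $1+O(1/R)$, uniformly in $t$, and $\psi$ is bounded and $1$-Lipschitz. Hence, for $(t,x)\in Q_\delta(R)$,
\[
\Big|\psi\Big(\frac{\chi(t,x)}R\Big)\Big|\leq|m_R(t)|+CO_R(t)+\frac{|\chi(t,x)-c_R(t)|}R+\frac CR.
\]
We average over $Q(r)\subseteq Q_\delta(R)$, where $r=\sqrt\delta R$. For fixed $\delta$, the averages of the last three terms tend to $0$, by lemma \ref{Flat}. At the points where $|\chi|>\e r$, the left hand side is at least $\psi(\e\sqrt\delta)$. Therefore
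\[
\limsup_{r\to\infty}\frac{|\{g\in Q(r):|\chi(\omega,g)|>\e r\}|}{|Q(r)|}\leq\frac{C_0\delta}{\psi(\e\sqrt\delta)}.
\]
The left hand side does not depend on $\delta$, and the right hand side tends to $0$ with $\delta$.
\end{proof}

\subsection{Sublinearity along the walk}
The set on which $\chi$ has a given size depends on the choice of the origin, so the crossing estimate does not apply to it directly. We therefore introduce a function of the environment that recognizes this size. Call $R$ \emph{good} for $\omega$ if
\[
\big|\{h\in Q(R):|\chi(\omega,h)|>R\}\big|\leq\frac12|Q(R)|.
\]
Let $\rho(\omega)$ be the least $R\in\{1,2,4,\dots\}$ such that all of $R,2R,4R,\dots$ are good for $\omega$, with $\rho(\omega)=\infty$ if there is none. We define
\begin{equation}\label{eq:Overlap}
A_k=\{2^k<\rho\leq2^{k+3}\},\qquad\text{so that}\qquad\sum_{k\geq0}\one_{A_k}\leq3.
\end{equation}

\begin{lemma}\label{Levels}
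Let $\chi$ be sublinear in density, and let $K\geq1$. For almost every $\omega$, the following holds for all large $k$, with $a=2^k$: if $g\in Q(Ka)$ and $2a\leq|\chi(\omega,g)|\leq6a$, then $\tau_g\omega\in A_k$.
\end{lemma}
\begin{proof}
If $R\geq a$ and $g\in Q(Ka)$, then $g+Q(R)\subseteq Q((K+1)R)$. By \eqref{eq:Density}, once $k$ is large, for all such $R$ and $g$ the inequality $|\chi(\omega,g+h)|\leq R/4$ holds for more than half of the $h\in Q(R)$. For these $h$, the cocycle identity gives
\[
\big|\chi(\tau_g\omega,h)+\chi(\omega,g)\big|\leq R/4.
\]
If $R=a$, it follows that $|\chi(\tau_g\omega,h)|>a$, so $a$ is not good for $\tau_g\omega$. If $R\geq8a$, it follows that $|\chi(\tau_g\omega,h)|\leq6a+R/4\leq R$, so $R$ is good for $\tau_g\omega$. Hence $a<\rho(\tau_g\omega)\leq8a$.
\end{proof}

We now sum the crossing estimate over the sets $A_k$. Summation over dyadic levels of this kind is familiar from Maz'ya's proof of the capacitary inequality \cite{Maz}. Set
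\[
R_t=\max\Big\{\sqrt t,\ \sup_{r\leq t}|X_r-rv|\Big\}.
\]

\begin{thm}\label{AlongTheWalk}
Let $\theta\in\Hh$, and let $\chi$ be a cocycle that solves $(\partial_t+L)\chi=-\dive\theta$ and is sublinear in density. Then, $\mathbf P$-almost surely,
\[
\sup_{r\leq t}|\chi(r,X_r)|=o(R_t)\qquad\text{as }t\to\infty.
\]
\end{thm}
\begin{proof}
We use the notation \eqref{eq:W}. Fix an integer $K\geq1$, and let $T_k=K^24^k$. By proposition \ref{Crossing} and \eqref{eq:Overlap},
\[
\sum_k\mathbf P\big(Z(A_k,T_k)>2^k\big)\leq CK^2\sum_k\E[\one_{A_k}W]\leq3CK^2\,\E W<\infty.
\]
Moreover, by \eqref{eq:SameEnergy},
\[
\sum_k\mathbf P\Big(\sup_{r\leq T_k}|Y_r-Y_{r-}|>2^k\Big)\leq K^2\,\E\sum_zp_z\sum_k4^k\one_{\{|\gamma_z|>2^k\}}\leq CK^2\|\gamma\|^2<\infty.
\]
By the Borel-Cantelli lemma, almost surely the following hold for all large $k$, with $a=2^k$: we have $Z(A_k,T_k)\leq a$, the jumps of $Y$ in $[0,T_k]$ have size at most $a$, and the conclusion of lemma \ref{Levels} is valid. We claim that, for these $k$,
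\begin{equation}\label{eq:Claim}
R_t\leq Ka\quad\Longrightarrow\quad\sup_{r\leq t}|Y_r|\leq5a.
\end{equation}

Suppose that this fails for some $t$. Then $t\leq T_k$, and the points $(r,X_r)$ and $(r,X_{r-})$ lie in $Q(Ka)$ for all $r\leq t$. Let $t_2\leq t$ be the first time at which $|Y|\geq5a$, and let
\[
t_1=\sup\{r<t_2:|Y_r|<2a\},
\]
which is well defined because $Y_0=0$. The bound on the jumps gives $|Y_{t_1}|\leq3a$ and $5a\leq|Y_{t_2}|\leq6a$. For $r\in(t_1,t_2]$, both $|Y_r|$ and $|Y_{r-}|=|\chi(r,X_{r-})|$ belong to $[2a,6a]$. By lemma \ref{Levels}, the walk stays in $A_k$ during $(t_1,t_2]$. Hence
\[
2a\leq|Y_{t_2}-Y_{t_1}|\leq Z(A_k,T_k)\leq a,
\]
a contradiction, which proves \eqref{eq:Claim}.

Given $t$, let $a$ be the least power of two with $Ka\geq R_t$. Since $R_t\to\infty$, \eqref{eq:Claim} shows that $\sup_{r\leq t}|Y_r|\leq10R_t/K$ for all large $t$. As $K$ is arbitrary, the theorem follows.
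\end{proof}

Note that neither (A2) nor ergodicity of $(S_t)$ was used in this theorem.

\section{The invariance principle}
We can now compare the walk with a martingale, and prove the first theorem of the introduction.

\begin{thm}\label{Main}
Assume (A1), (A2) and (A3). Let $\chi^j$ be the cocycle of proposition \ref{Existence} for $\theta=\Theta^j$, let $\gamma^j$ be its gradient, and set
\[
\Sigma_{ij}=\E\sum_zp_z(z_i+\gamma_z^i)(z_j+\gamma_z^j).
\]
Then the quenched invariance principle and the law of the iterated logarithm hold at almost every $\omega$, with the matrix $\Sigma$. Moreover,
\begin{equation}\label{eq:Lower}
\xi\cdot\Sigma\xi\geq2\sum_{i=1}^d\frac{\xi_i^2}{\E[1/s_{e_i}]}\qquad\text{for all }\xi\in\R^d.
\end{equation}
\end{thm}
\begin{proof}
Write $\chi=(\chi^1,\dots,\chi^d)$ and $\gamma=(\gamma^1,\dots,\gamma^d)$, and let
\[
M_t=X_t-tv+\chi(t,X_t).
\]
Since $\dive\Theta^j=V_j-v_j$, equation \eqref{eq:Corrector} reads $\beta^j-v_j=-\sum_zp_z(z_j+\gamma^j_z)$. By \eqref{eq:Y}, $M^j$ is the martingale $M[\iota^j+\gamma^j]$.

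Proposition \ref{InDensity} and theorem \ref{AlongTheWalk} show that $\sup_{r\leq t}|X_r-rv-M_r|=o(R_t)$. In particular, $R_t\leq\sqrt t+\sup_{r\leq t}|M_r|+o(R_t)$. After absorbing the last term we obtain, $\mathbf P$-almost surely,
\begin{equation}\label{eq:Approximation}
\sup_{r\leq t}|X_r-rv-M_r|=o\Big(\sqrt t+\sup_{r\leq t}|M_r|\Big).
\end{equation}

By lemma \ref{Ergodicity} and Birkhoff's theorem, $\mathbf P$-almost surely we have $\langle M^i,M^j\rangle_t/t\to\Sigma_{ij}$ and, for every integer $N$,
\[
\frac1t\int_0^t\sum_z\Big(p_z|z+\gamma_z|^2\one_{\{|z+\gamma_z|>N\}}\Big)(\omega_r)\,dr\to\E\sum_zp_z|z+\gamma_z|^2\one_{\{|z+\gamma_z|>N\}}.
\]
The right hand side tends to $0$ as $N\to\infty$. By Fubini's theorem, for almost every $\omega$ these limits and \eqref{eq:Approximation} hold $P^\omega$-almost surely. For such $\omega$, item (ii) of section \ref{sec:Limit} shows that $M_{nt}/\sqrt n$ converges under $P^\omega$ to Brownian motion with covariance $\Sigma$. The variables $\sup_{r\leq nT}|M_r|/\sqrt n$ are then tight for each $T$, so \eqref{eq:Approximation} gives
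\[
\frac1{\sqrt n}\sup_{r\leq nT}|X_r-rv-M_r|\to0\qquad\text{in }P^\omega\text{-probability}.
\]
This proves the invariance principle.

For the law of the iterated logarithm, choose $h>0$ such that the map $S_h$ is ergodic. All but countably many $h$ have this property, since the ergodic semiflow $(S_t)$ has at most countably many eigenvalues. The increments $M_{(n+1)h}-M_{nh}=M_h\circ S_h^n$ form a stationary, ergodic sequence of martingale differences, with covariance $h\Sigma$. In addition, $\sup_{r\leq h}|M_r|\in L^2(\mathbf P)$, so
\[
\sup_{r\leq h}|M_{nh+r}-M_{nh}|=o(\sqrt n)
\]
almost surely. Item (iii) of section \ref{sec:Limit} now gives the law of the iterated logarithm for $\xi\cdot M_t$, first for all rational $\xi$, and then for all $\xi$ by continuity. The right hand side of \eqref{eq:Approximation} is therefore $o(\sqrt{t\log\log t})$, and the same law holds for $X_t-tv$.

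Finally, let $\eta_z=\xi\cdot(z+\gamma_z)$. By \eqref{eq:Closed} we have $\E\eta_{e_i}=\xi_i$, so $\xi_i^2\leq\E[1/s_{e_i}]\,\E[s_{e_i}\eta_{e_i}^2]$. On the other hand, \eqref{eq:SameEnergy} shows that $\xi\cdot\Sigma\xi=\E\sum_zs_z\eta_z^2\geq2\sum_i\E[s_{e_i}\eta_{e_i}^2]$. This proves \eqref{eq:Lower}.
\end{proof}

Corollary \ref{IntroCor} follows from this theorem and lemmas \ref{Stream} and \ref{Cycles}.

\section{The case of percolation clusters}
We finally allow the conductances to vanish. Since theorem \ref{AlongTheWalk} does not use (A2), the task is to construct a corrector which is sublinear in density. For reversible walks this was done in \cite{BB} and \cite{BP}, and we use the same percolation estimates.

In this section $d\geq2$ and the environment is static. We assume that each nearest neighbor edge is declared open or closed, in a way that commutes with the shifts, and that the open edges form a supercritical Bernoulli percolation. We also assume that $s\geq\kappa$ on the open edges, for a constant $\kappa>0$. Let $\Cc_0$ be the infinite open cluster, and let $\Cc\supseteq\Cc_0$ be the set of sites joined to $\Cc_0$ by edges with $s>0$. Let $\pi(x)$ be the point of $\Cc_0$ closest to $x$, with ties broken lexicographically.

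We recall two estimates, in which $c,C>0$ depend on the dimension and the percolation parameter. First, $\Pp(|\pi(0)|\geq n)\leq Ce^{-cn}$; see \cite[Section 4]{BB}. Second, the probability that $x$ and $y$ are joined by an open path, but by none of length at most $C|x-y|$, is at most $Ce^{-c|x-y|}$ \cite[Theorem 1.1]{AP}.

\begin{lemma}\label{Extension}
For bounded $u$, let $u^\pi(\omega)=u(\tau_{\pi(0)}\omega)$. Then $\E|\nabla_{e_i}u^\pi|\leq C\kappa^{-1/2}\|\nabla u\|$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the least $n$ such that $\pi(0)$ and $\pi(e_i)$ are joined by an open path in $[-n,n]^d$. Outside an event of probability $Cn^{2d}e^{-cn}$, each of the points $0$, $e_i$ and $4ne_1$ is at distance less than $n$ from $\Cc_0$, and any two sites of $\Cc_0\cap[-5n,5n]^d$ at distance at least $n$ are joined by an open path of length at most $Cn$. Joining $\pi(0)$ and $\pi(e_i)$ to $\pi(4ne_1)$, we then see that $\Lambda\leq C'n$. Hence $\Pp(\Lambda\geq n)$ decays exponentially.

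The increment $|\nabla_{e_i}u^\pi|$ is bounded by the sum of the absolute increments of $x\mapsto u(\tau_x\omega)$ over the open edges in $[-\Lambda,\Lambda]^d$. The Cauchy-Schwarz inequality, applied to each edge, gives
\[
\E|\nabla_{e_i}u^\pi|\leq C\kappa^{-1/2}\|\nabla u\|\sum_{x\in\Z^d}\Pp(\Lambda\geq|x|)^{1/2},
\]
and the series converges.
\end{proof}

\begin{thm}\label{Percolation}
In the setting of this section, assume (A1) and (A3), with $v=0$. Then the quenched invariance principle and the law of the iterated logarithm hold, with a deterministic and positive definite matrix $\Sigma$, at almost every $\omega$ in $\Omega_0=\{0\in\Cc\}$.
\end{thm}
\begin{proof}
No edge with $s>0$ leaves $\Cc$. Hence the rates $\one_{\Omega_0}p_z$ are doubly stochastic, and they define the same walk on $\Cc$. They satisfy (A3) with zero velocity, as we see by applying (A3) to $\one_{\Omega_0}u$. We may thus assume that the rates vanish outside $\Cc$.

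Fix $j$, and let $\gamma\in\Hh_\nabla$ be given by lemma \ref{Weak} for $\theta=\Theta^j$, so that \eqref{eq:Corrector} holds with $\beta=0$. Choose bounded functions $u_n$ such that $\nabla u_n\to\gamma$ in $\Hh$, and also almost surely on every edge with $s>0$. Since $\Cc$ is connected by such edges, the limits
\[
\Gamma(x,y)=\lim_n\big(u_n(\tau_y\omega)-u_n(\tau_x\omega)\big),\qquad x,y\in\Cc,
\]
exist on an invariant set of full measure. Let $\bar\pi(x)=x$ for $x\in\Cc$, and $\bar\pi(x)=\pi(x)$ otherwise. We define two cocycles, independent of time, by
\[
\chi(x)=\Gamma(\bar\pi(0),\bar\pi(x)),\qquad\tilde\chi(x)=\Gamma(\pi(0),\pi(x)).
\]
The gradient of $\chi$ agrees with $\gamma$ wherever $s>0$, so $\chi$ solves $(\partial_t+L)\chi=-\dive\Theta^j$.

By lemma \ref{Extension}, $\tilde\chi(e_i)$ is the limit of $\nabla_{e_i}u_n^\pi$ in $L^1(\Pp)$. Hence the gradient of $\tilde\chi$ satisfies \eqref{eq:L1Closure}. Since $v=0$ and $\tilde\chi$ does not depend on time, the second limit in lemma \ref{Flat} shows that $\tilde\chi$ is sublinear in density. Moreover,
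\[
\chi(x)-\tilde\chi(x)=w(\tau_x\omega)-w(\omega),\qquad w=\Gamma(\pi(0),\bar\pi(0)).
\]
The sites at which $|w(\tau_x\omega)|>N$ have density $\Pp(|w|>N)$, which tends to $0$ as $N\to\infty$. Therefore $\chi$ is sublinear in density, and theorem \ref{AlongTheWalk} applies to it. Doing this for each $j$, we obtain a vector valued cocycle, again denoted by $\chi$, with gradient $\gamma$, for which \eqref{eq:Approximation} holds.

The event $\Omega_0$ is invariant under $(S_t)$. If $\|\nabla f\|=0$, then $x\mapsto f(\tau_x\omega)$ is constant on $\Cc$, so $f^\pi$ is invariant under the shifts, and $f$ is almost surely constant on $\Omega_0$. By lemma \ref{Ergodicity}, $(S_t)$ is ergodic for $\mathbf P(\,\cdot\,|\,\Omega_0)$. The two limit theorems now follow from \eqref{eq:Approximation} exactly as in the proof of theorem \ref{Main}, with
\[
\Sigma_{ij}=\E\Big[\sum_zp_z(z_i+\gamma_z^i)(z_j+\gamma_z^j)\,\Big|\,\Omega_0\Big].
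\]

It remains to show that $\Sigma$ is positive definite. If $\xi\cdot\Sigma\xi=0$, then $\xi\cdot(z+\gamma_z)=0$ on all edges with $s>0$, by \eqref{eq:SameEnergy}. Hence, on $\Omega_0$, we have $\xi\cdot\chi(x)=-\xi\cdot x$ for all $x\in\Cc$. Since $\chi$ is sublinear in density, for every $\e>0$ all but $o(R^d)$ sites of $\Cc\cap B(0,R)$ lie in the slab $|\xi\cdot x|\leq\e R$. As $\Cc$ has positive density, this forces $\xi=0$.
\end{proof}

\begin{thebibliography}{BCKW21}

\bibitem[ACDS18]{ACDS}
S.~Andres, A.~Chiarini, J.-D. Deuschel, and M.~Slowik, \emph{Quenched invariance principle for random walks with time-dependent ergodic degenerate weights}, Ann. Probab. \textbf{46} (2018), 302--336.

\bibitem[ADS15]{ADS}
S.~Andres, J.-D. Deuschel, and M.~Slowik, \emph{Invariance principle for the random conductance model in a degenerate ergodic environment}, Ann. Probab. \textbf{43} (2015), 1866--1891.

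\bibitem[AP96]{AP}
P.~Antal and A.~Pisztora, \emph{On the chemical distance for supercritical Bernoulli percolation}, Ann. Probab. \textbf{24} (1996), 1036--1048.

\bibitem[BB07]{BB}
N.~Berger and M.~Biskup, \emph{Quenched invariance principle for simple random walk on percolation clusters}, Probab. Theory Related Fields \textbf{137} (2007), 83--120.

\bibitem[BBT16]{BBT}
M.~Barlow, K.~Burdzy, and \'A.~Tim\'ar, \emph{Comparison of quenched and annealed invariance principles for random conductance model}, Probab. Theory Related Fields \textbf{164} (2016), 741--770.

\bibitem[BCKW21]{BCKW}
M.~Biskup, X.~Chen, T.~Kumagai, and J.~Wang, \emph{Quenched invariance principle for a class of random conductance models with long-range jumps}, Probab. Theory Related Fields \textbf{180} (2021), 847--889.

\bibitem[BM15]{BM}
M.~Ba and P.~Mathieu, \emph{A Sobolev inequality and the individual invariance principle for diffusions in a periodic potential}, SIAM J. Math. Anal. \textbf{47} (2015), 2022--2043.

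\bibitem[BP07]{BP}
M.~Biskup and T.~M. Prescott, \emph{Functional CLT for random walk among bounded random conductances}, Electron. J. Probab. \textbf{12} (2007), 1323--1348.

\bibitem[BS20]{BS}
P.~Bella and M.~Sch\"affner, \emph{Quenched invariance principle for random walks among random degenerate conductances}, Ann. Probab. \textbf{48} (2020), 296--316.

\bibitem[DK08]{DK}
J.-D. Deuschel and H.~K\"osters, \emph{The quenched invariance principle for random walks in random environments admitting a bounded cycle representation}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{44} (2008), 574--591.

\bibitem[DSW24]{DSW}
J.-D. Deuschel, M.~Slowik, and W.~Weng, \emph{Quenched invariance principle for random walks in random environments admitting a cycle decomposition}, arXiv:2411.06861 (2024).

\bibitem[FK99]{FK}
A.~Fannjiang and T.~Komorowski, \emph{An invariance principle for diffusion in turbulence}, Ann. Probab. \textbf{27} (1999), 751--781.

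\bibitem[JS03]{JS}
J.~Jacod and A.~N. Shiryaev, \emph{Limit theorems for stochastic processes}, second ed., Springer, Berlin, 2003.

\bibitem[Koz85]{Koz}
S.~M. Kozlov, \emph{The method of averaging and walks in inhomogeneous environments}, Russian Math. Surveys \textbf{40} (1985), no.~2, 73--145.

\bibitem[KP01]{KP}
C.~E. Kenig and J.~Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. \textbf{45} (2001), 199--217.

\bibitem[Kre85]{Kre}
U.~Krengel, \emph{Ergodic theorems}, de Gruyter, Berlin, 1985.

\bibitem[KT17]{KT}
G.~Kozma and B.~T\'oth, \emph{Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices}, Ann. Probab. \textbf{45} (2017), 4307--4347.

\bibitem[LTV18]{LTV}
S.~Ledger, B.~T\'oth, and B.~Valk\'o, \emph{Random walk on the randomly-oriented Manhattan lattice}, Electron. Commun. Probab. \textbf{23} (2018).

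\bibitem[LZ88]{LZ}
T.~J. Lyons and W.~Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque \textbf{157--158} (1988), 249--271.

\bibitem[Maz11]{Maz}
V.~Maz'ya, \emph{Sobolev spaces with applications to elliptic partial differential equations}, second ed., Springer, Heidelberg, 2011.

\bibitem[Oel88]{Oel}
K.~Oelschl\"ager, \emph{Homogenization of a diffusion process in a divergence-free random field}, Ann. Probab. \textbf{16} (1988), 1084--1126.

\bibitem[Sak17]{Sak}
G.~Sakellaris, \emph{Boundary value problems in Lipschitz domains for equations with drifts}, arXiv preprint (2017).

\bibitem[Sto70]{Sto}
W.~F. Stout, \emph{The Hartman-Wintner law of the iterated logarithm for martingales}, Ann. Math. Statist. \textbf{41} (1970), 2158--2160.

\bibitem[SVY00]{SVY}
S.~Sethuraman, S.~R.~S. Varadhan, and H.-T. Yau, \emph{Diffusive limit of a tagged particle in asymmetric simple exclusion processes}, Comm. Pure Appl. Math. \textbf{53} (2000), 972--1006.

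\bibitem[T\'ot18]{Toth18}
B.~T\'oth, \emph{Quenched central limit theorem for random walks in doubly stochastic random environment}, Ann. Probab. \textbf{46} (2018), 3558--3577.

\bibitem[T\'ot26]{Toth26}
B.~T\'oth, \emph{Central limit theorem for random walk in degenerate divergence-free random environment: $\mathcal H_{-1}$ reloaded with relaxed ellipticity}, arXiv:2602.16479 (2026).

\bibitem[Wu99]{Wu}
L.~Wu, \emph{Forward-backward martingale decomposition and compactness results for additive functionals of stationary ergodic Markov processes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{35} (1999), 121--141.

\end{thebibliography}

\end{document}
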